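\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Rank}{\operatorname{Rank}}
\newcommand{\gr}{\operatorname{gr}}

\title{A Linear Lower Bound on the Number of Positive Lyapunov Exponents of a Family of Riemann Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\begin{abstract}
Let $\Pi(t)$ be the period matrix of a nonconstant holomorphic family of Riemann surfaces of genus $g$ over a disc. We prove that $\Pi(t)-\Pi(s)$ has rank at least $(g-8)/25$ for generic $s$ and $t$, even though the derivative of $\Pi$ may have rank one. The linear growth in $g$ is optimal. Consequently, the algebraic monodromy group of every non-isotrivial family of curves contains an element that expands at least $(g-8)/25$ directions. For an ergodic $\mathrm{SL}_2(\R)$-invariant measure on quadratic differentials with any number of simple poles, either the Kontsevich-Zorich spectrum vanishes or at least $(g-8)/25$ exponents are positive. Finally, a Shimura variety of unitary type and signature $(p,q)$ contains only finitely many Jacobians once $p+q>50q+8$.
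\end{abstract}

\section{Introduction}

The first cohomology groups of a family of genus $g$ Riemann surfaces form a flat symplectic bundle. Over the Teichm\"uller geodesic flow this bundle is the Kontsevich-Zorich cocycle \cite{KZ}, whose Lyapunov exponents are $\lambda_1\geq\cdots\geq\lambda_g\geq0$ and their negatives. A question of Veech asks how degenerate this spectrum can be. For Abelian differentials the extreme case $\lambda_2=\cdots=\lambda_g=0$ is now understood. It occurs for an example of Forni in genus three \cite{Forni} and for an example of Forni and Matheus in genus four \cite{FM}. Aulicino \cite{Aul1} attacked the classification by studying Teichm\"uller discs along which the derivative of the period matrix has rank one. His work, together with \cite{Moller,Aul2,AN}, shows that there are no other examples in genus $g\geq2$. The formula of Eskin, Kontsevich and Zorich \cite{EKZ} gives more in large genus: for Abelian differentials, more than $(g-1)/6$ exponents are positive.

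These results depend on the flat geometry of a holomorphic Abelian differential. They say nothing about a general family of curves. The formula of \cite{EKZ} also gives no lower bound for quadratic differentials with many poles, where the whole spectrum can vanish \cite{GH}. On the other hand, Filip \cite{Filip2} showed that zero exponents are always forced by the monodromy group. The main sources of them are compact factors and factors $\mathrm{SU}(p,q)$ with $p>q$. Compact factors are controlled in every algebraic family. Xiao \cite{Xiao} proved that the fixed part of a non-isotrivial family of Jacobians has dimension at most $(5g+1)/6$, and Chen, Lu and Zuo \cite{CLZ} extended this to the flat unitary part of the Hodge bundle. To our knowledge no comparable bound was available for the second source. For example, it was not known whether a moving family of Jacobians of large genus can have monodromy in $\mathrm{SU}(g-1,1)$.

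We prove a bound that covers all sources of degeneracy at once and holds for every holomorphic disc in Teichm\"uller space.

\begin{theorem}
\label{Main}
Let $\{X_t\}_{t\in\Delta}$ be a nonconstant holomorphic family of marked Riemann surfaces of genus $g\geq2$ over a disc, with period matrices $\Pi(t)$. For all $(s,t)$ outside a proper analytic subset of $\Delta\times\Delta$,
$$\Rank\big(\Pi(t)-\Pi(s)\big)\geq\frac{g-8}{25}.$$
\end{theorem}

The theorem cannot be proved by looking at the first derivative alone. If one moves a single simple branch point of a covering of a fixed surface, then $\Pi'(t)$ has rank at most one for all $t$; see \cite{GT} for more on families where this rank is small. We give three applications.

\begin{theorem}
\label{Monodromy}
Let $G\subset\mathrm{Sp}(2g,\R)$ be the Zariski closure of the monodromy group of a non-isotrivial smooth projective family of curves of genus $g\geq2$ over a smooth connected quasi-projective base. Then $G$ contains a diagonalizable element with positive eigenvalues, at least $(g-8)/25$ of which are greater than one.
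\end{theorem}

\begin{theorem}
\label{Spectrum}
Let $\nu$ be an ergodic $\mathrm{SL}_2(\R)$-invariant probability measure on a stratum of quadratic differentials with at most simple poles on surfaces $X$ of genus $g\geq2$. Either all Lyapunov exponents of the Kontsevich-Zorich cocycle on $H^1(X,\R)$ are zero, or at least $(g-8)/25$ of them are positive.
\end{theorem}

\begin{theorem}
\label{Shimura}
Let $Z\subset\mathcal{A}_g$ be a Shimura variety parametrizing principally polarized Abelian varieties with an action of an order in a CM field. Let $(p_1,q_1),\ldots,(p_n,q_n)$ be the signatures at the pairs of conjugate embeddings, with $p_i\geq q_i$. If $g>50(q_1+\cdots+q_n)+8$, then $Z$ contains only finitely many Jacobians of smooth curves. In particular, this holds for every Picard modular variety of signature $(g-1,1)$ with $g\geq59$.
\end{theorem}

Earlier results on unitary Shimura varieties, such as those of \cite{CLZ}, say that $Z$ itself is not generically contained in the Torelli locus. Theorem \ref{Shimura} excludes every curve in $Z$.

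We do not obtain the optimal constant. The examples of Section \ref{ExampleSect} show that the bound in Theorem \ref{Main} cannot exceed $(g-1)/3$, and we expect that value to be correct. In the special case of Abelian differentials, the constant of \cite{EKZ} is better than ours.

The proof begins by showing that a family of small rank is obtained by deforming the surface near a small number of points, cf. Proposition \ref{SmallSupport}. Here we use supporting divisors and the Clifford-type estimate of Gonz\'alez-Alonso \cite{GA} and Barja, Gonz\'alez-Alonso and Naranjo \cite{BGN}. Second derivatives of the period map in such directions are studied in \cite{CFP}. We need derivatives of all orders, and we control them by filtering cohomology according to the behavior of differentials at the chosen points. The filtration is in the spirit of the one used for isolated singularities in \cite{SS}. It turns the rank into a sum of ranks of explicit bilinear forms, cf. Proposition \ref{RankSum}.

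These forms are degenerate only when there are many meromorphic functions with poles of low order. Functions can be multiplied, and a linear version of Kneser's addition theorem shows that their products soon realize almost every polar part, cf. Lemma \ref{Products}. The genus is the number of polar parts that are not realized, so it is bounded in terms of the rank, cf. Proposition \ref{GenusBound}. The applications are derived in Section \ref{AppSect}.

\section{Preliminaries}

\subsection{The Rank of a Family}

A \emph{family} is a proper holomorphic submersion $\X\to\Delta$ over a disc, whose fibers $X_t$ are connected surfaces of genus $g\geq2$. After choosing a marking it defines a holomorphic map from $\Delta$ to Teichm\"uller space. The family is \emph{nonconstant} if this map is. To \emph{shrink} $\Delta$ means to replace it by a smaller disc, not necessarily with the same center.

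The marking identifies all the groups $H^1(X_t,\C)$ with one vector space $H$. Let $E_t\subset H$ be the space of holomorphic Abelian differentials on $X_t$. In a symplectic basis, $E_t$ is the graph of $\Pi(t)$. Therefore,
\begin{equation}
\label{RankCodim}
\Rank\big(\Pi(t)-\Pi(s)\big)=g-\dim(E_s\cap E_t).
\end{equation}

\begin{definition}
The \emph{rank} $r$ of the family is the maximum of (\ref{RankCodim}) over all $s,t\in\Delta$.
\end{definition}

The maximum is attained outside a proper analytic subset of $\Delta\times\Delta$, so $r$ does not change when $\Delta$ is shrunk. Taking a limit of difference quotients shows that $\Rank\Pi'(t)\leq r$ for all $t$.

Let $\xi_t\in H^1(X_t,K^{-1})$ be the Kodaira-Spencer class, where $K$ is the canonical bundle. By Serre duality it is a linear form on $H^0(X_t,K^2)$. Rauch's formula says that $\Pi'(t)$ is a nonzero constant times the matrix of the bilinear form $(\alpha,\beta)\mapsto\xi_t(\alpha\beta)$ on $E_t$. Hence this form has rank at most $r$.

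\subsection{Three Classical Results}

\begin{theorem}[Nagata \cite{Nagata}]
\label{NagataThm}
A vector bundle of rank two and degree $\delta$ on a compact Riemann surface of genus $\gamma$ has a line subbundle of degree at least $(\delta-\gamma)/2$.
\end{theorem}

For a line bundle $L$, put $\operatorname{Cliff}(L)=\deg L-2h^0(L)+2$. The Riemann-Roch theorem gives $\operatorname{Cliff}(L)=\operatorname{Cliff}(K\otimes L^{-1})$.

\begin{lemma}[Beauville \cite{Beauville}, Lemme 5.1]
\label{BeauvilleLem}
Let $X$ have genus $g\geq2$, and let $0\leq\deg L\leq g-1$. Either $3\operatorname{Cliff}(L)\geq\deg L-2$, or $X$ is a double cover of a surface of genus $\gamma\leq\operatorname{Cliff}(L)/2$.
\end{lemma}

\begin{proof}
Let $n=h^0(L)-1$. If the first alternative fails, then $\deg L\leq3n-2$ and $n\geq2$. The map to $\mathbb{P}^n$ defined by $L$ then has degree one or two onto its image. In degree one, Castelnuovo's bound would give $g\leq\deg L-1$. So the degree is two. The normalization of the image carries a linear series of dimension $n$ and degree at most $\frac12\deg L<2n$. This series is nonspecial by Clifford's theorem, so $\gamma\leq\frac12\deg L-n$.
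\end{proof}

Let $\Omega$ be a finite set and $\C^\Omega$ the algebra of functions on it. For subspaces $S$ and $T$, let $ST$ be the span of their products. The \emph{stabilizer} of $T$ is the subalgebra $\{x\mid xT\subset T\}$. Every subalgebra containing $1$ consists of the functions that are constant on the blocks of some partition of $\Omega$. We use the following case of the linear Kneser theorem.

\begin{theorem}[Mirandola-Z\'emor \cite{MZ}, Beck-Lecouvey \cite{BL}]
\label{Kneser}
Let $S,T\subset\C^\Omega$ be subspaces containing $1$. If the stabilizer of $ST$ consists of the constants, then $\dim ST\geq\dim S+\dim T-1$.
\end{theorem}

\section{The Support of the Derivative of the Period Matrix}

In this section we show that the Kodaira-Spencer class of a family of small rank is concentrated on a small divisor. Double covers need a separate argument on the quotient surface, so we allow a general line bundle in place of $K$.

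\begin{definition}
Let $M$ be a line bundle on a compact Riemann surface $C$, and let $\xi$ be a linear form on $H^0(C,M^2)$. An effective divisor $D$ \emph{supports} $\xi$ if $\xi$ vanishes on $H^0(C,M^2(-D))$. Let $d(\xi)$ be the least degree of such a divisor.
\end{definition}

\begin{lemma}
\label{SupportLem}
Let $C$ have genus $\gamma$, and assume $2\deg M+2>3\gamma$.
\begin{itemize}
\item[(1)] We have $d(\xi)\leq\deg M+1-\gamma/2$.
\item[(2)] If $D$ supports $\xi$ and has degree $d(\xi)$, then the form $\xi(\alpha\beta)$ on $H^0(C,M)$ has rank at least $2\big(h^0(M)-h^0(M(-D))\big)-\deg D$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L=M^2\otimes K_C^{-1}$, which has degree $\delta=2\deg M+2-2\gamma>\gamma$. By Serre duality, $\xi$ is the class of an extension $0\to\mathcal{O}\to W\to L\to0$. Theorem \ref{NagataThm} gives a line subbundle of $W$ of degree at least $(\delta-\gamma)/2>0$. It is not contained in $\mathcal{O}$, so it maps isomorphically onto $L(-D)$ for an effective divisor $D$ of degree at most $(\delta+\gamma)/2$. The extension splits over $L(-D)$, which means that $D$ supports $\xi$. This proves (1).

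In (2), the form $\xi$ is induced by a linear form $\ell$ on $H^0(M^2|_D)$. By minimality, $\ell$ does not vanish on any nonzero $\mathcal{O}_D$-submodule. Hence $\ell(xy)$ is a nondegenerate bilinear form on $H^0(M|_D)$, a space of dimension $\deg D$. Its restriction to a subspace of dimension $c$ has rank at least $2c-\deg D$. Apply this to the image of $H^0(C,M)$.
\end{proof}

\begin{proposition}
\label{SmallSupport}
If a family has rank $r$ and $g>6r+6$, then $d(\xi_t)\leq3r+2$ for all $t$ outside a countable set.
\end{proposition}

\begin{proof}
Let $Y$ be the set of $t$ such that $X_t$ is a double cover of a surface of genus at most $r/2$.

First suppose that $t\notin Y$. Let $D$ support $\xi_t$ and have degree $d=d(\xi_t)$. Lemma \ref{SupportLem} with $M=K$, together with the Riemann-Roch theorem, gives
$$d\leq\frac{3g-2}{2}\qquad\text{and}\qquad\operatorname{Cliff}(\mathcal{O}(D))\leq r.$$
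If $d\geq g$, then $K(-D)$ has degree between $(g-2)/2$ and $g-2$. Lemma \ref{BeauvilleLem} then gives $3r\geq(g-2)/2-2$, contrary to our assumption. Thus $d\leq g-1$, and Lemma \ref{BeauvilleLem} gives $d\leq3r+2$. This completes the proof if $Y$ is countable.

Now suppose that $Y$ is uncountable. There are countably many involutions in the mapping class group, and the fixed locus of each is a closed analytic subset of Teichm\"uller space. Hence the whole family lies in the fixed locus of one involution, whose quotient has genus $\gamma\leq r/2$. In particular, every $\xi_t$ is invariant.

Fix $t$ and let $\pi:X_t\to C$ be the quotient map. Write $\pi_*\mathcal{O}=\mathcal{O}\oplus\eta^{-1}$ and $M=K_C\otimes\eta$. Then $\pi^*M=K$, $\deg M=g-1$ and $h^0(M)=g-\gamma$. The sections of $M$ are the anti-invariant Abelian differentials, and the sections of $M^2$ are the invariant quadratic differentials. Let $\bar D$ be a divisor of least degree supporting the restriction of $\xi_t$ to $H^0(C,M^2)$. Since $\xi_t$ is invariant, $\pi^*\bar D$ supports $\xi_t$. Also $\deg\bar D\leq g-\gamma/2$ by Lemma \ref{SupportLem}(1).

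If $M(-\bar D)$ were special, it would have at most $\gamma$ independent sections. Lemma \ref{SupportLem}(2) would give
$$r\geq2(g-2\gamma)-(g-\gamma/2)\geq g-7r/4,$$
which is impossible. So $M(-\bar D)$ is nonspecial and $h^0(M)-h^0(M(-\bar D))=\deg\bar D$. Lemma \ref{SupportLem}(2) now gives $\deg\bar D\leq r$, and therefore $d(\xi_t)\leq2r$.
\end{proof}

\section{Higher Derivatives of the Period Matrix}

The main result of this section is Proposition \ref{RankSum}, a lower bound for $r$ that takes derivatives of all orders into account. Throughout, the family is nonconstant and $g\geq3$.

\subsection{A Normal Form for the Deformation}

\begin{lemma}
\label{NormalForm}
After shrinking $\Delta$, the number $d=d(\xi_t)$ is positive and independent of $t$, and there exist the following:
\begin{itemize}
\item[(1)] disjoint sections $p_1,\ldots,p_k$ of $\X\to\Delta$ and integers $e_i\geq2$ with $\sum_i(e_i-1)=d$,
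\item[(2)] a vector field $V$ that lifts $\partial/\partial t$ and is holomorphic away from the $p_i$,
\item[(3)] coordinates $(z_i,t)$ near $p_i=\{z_i=0\}$ in which
$$V=\frac{\partial}{\partial t}-\frac{1}{e_i}z_i^{1-e_i}\frac{\partial}{\partial z_i}.$$
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{SupportLem}, $d(\xi_t)\leq(3g-2)/2<2g-2$. For divisors $D$ of a fixed degree $j<2g-2$, the number $h^0(K^2(-D))$ is constant. Hence the pairs $(t,D)$ such that $D$ supports $\xi_t$ form a closed analytic subset of the relative symmetric product. This set is proper over $\Delta$, so its image is either discrete or all of $\Delta$. It follows that $d(\xi_t)$ takes a constant value $d$ outside a discrete set, and $d\geq1$ because the family is nonconstant. After shrinking $\Delta$ we can choose supporting divisors $D_t$ of degree $d$ that vary holomorphically and have constant multiplicities. Write $D_t=\sum_i(e_i-1)p_i(t)$.

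The spaces $H^1(X_t,K^{-1}(D_t))$ form a vector bundle over $\Delta$, and the image of $\xi_t$ in this bundle is zero. That image is the obstruction to lifting $\partial/\partial t$ to a vector field $V$ whose vertical part has poles bounded by $D_t$. Thus $V$ exists. By minimality, its polar divisor on $X_t$ is exactly $D_t$.

Choose coordinates $(w,t)$ near $p_i=\{w=0\}$ and put $e=e_i$. Then $V=\partial_t+c\,w^{1-e}\partial_w$, where $c$ is holomorphic and does not vanish near $p_i$. The field $w^{e-1}V$ is holomorphic and transverse to $p_i$. After shrinking, it has a first integral $u$ equal to $t$ on $p_i$. The equation $c\,\partial_wu=-w^{e-1}\partial_tu$ shows that $u-t$ is $w^e$ times a nonvanishing function. So $u-t=z^e$ for a new coordinate $z$, and $Vu=0$ gives the stated formula.
\end{proof}

We will use the normal form through the identity
\begin{equation}
\label{Action}
V\big(a(t)z_i^j\big)=-\frac{j}{e_i}\,a(t)\,z_i^{j-e_i}+a'(t)\,z_i^j.
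\end{equation}

\subsection{Symbols}

Assign the \emph{weight} $j/e_i$ to the monomial $z_i^j$. By (\ref{Action}), $V$ lowers weights by at most one. Let
$$A=\prod_{i=1}^k\C[z_i]/(z_i^{e_i}-1).$$
This is the algebra $\C^\Omega$, where $\Omega$ is the disjoint union of the groups of $e_i$-th roots of unity. It has dimension $m=d+k$. Multiplication by $\exp(2\pi\sqrt{-1}/e_i)$ on the $i$-th group defines a permutation $\sigma$ of $\Omega$, with $k$ cycles and no fixed point.

For $\mu\in\mathbb{Q}$, let $A_\mu\subset A$ be spanned by the monomials whose weight is congruent to $\mu$ modulo one. These are the eigenspaces of $\sigma$. The bilinear form
$$\langle x,y\rangle=\sum_{\omega\in\Omega}x(\omega)y(\omega)$$
satisfies $\langle z_i^j,z_i^{-j}\rangle=e_i$ and pairs $A_\mu$ perfectly with $A_{-\mu}$. Let $A'$ be the sum of the $A_\mu$ with $\mu\notin\mathbb{Z}$. Then $\dim A'=d$ and $\dim A_0=k$.

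From now on, functions and differentials on $X_t$ are meromorphic with poles only at the $p_i$, and differentials have no residues.

\begin{definition}
A function has \emph{order at least $\mu$} if its Laurent expansions at $p_1,\ldots,p_k$ contain only monomials of weight at least $\mu$. Its \emph{symbol} in $A_\mu$ is then the sum of its terms of weight exactly $\mu$. The order and symbol of a differential are those of its local primitives with zero constant term.
\end{definition}

For $\mu>0$, let $R_\mu\subset A_{-\mu}$ be the space of symbols of functions of order at least $-\mu$. Let $G_\mu\subset A_\mu$ be the space of symbols of differentials of order at least $\mu$. Such differentials are holomorphic, and
\begin{equation}
\label{GenusSum}
g=\sum_{\mu>0}\dim G_\mu.
\end{equation}

\begin{lemma}
\label{SymbolLem}
After shrinking $\Delta$, the dimensions of $R_\mu$ and $G_\mu$ do not depend on $t$, and the following hold on every fiber for all $\mu,\mu'>0$.
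\begin{itemize}
\item[(1)] $G_\mu$ is the annihilator of $R_\mu$ in $A_\mu$.
\item[(2)] $R_\mu R_{\mu'}\subset R_{\mu+\mu'}$.
\item[(3)] $R_\mu\subset R_{\mu+1}$ and $G_{\mu+1}\subset G_\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $P=\sum_i\lfloor\mu e_i\rfloor p_i$ and $P^-=\sum_i(\lceil\mu e_i\rceil-1)p_i$. Then
$$R_\mu=H^0(\mathcal{O}(P))/H^0(\mathcal{O}(P^-)),\qquad G_\mu=H^0(K(-P^-))/H^0(K(-P)).$$
Only finitely many of these divisors have degree at most $2g-2$. Shrink $\Delta$ so that all the dimensions involved are constant. By Grauert's theorem, every such function or differential on one fiber then extends holomorphically to nearby fibers.

If a function $f$ and a differential $\alpha$ have symbols $x\in R_\mu$ and $y\in G_\mu$, then the residues of $f\alpha$ add up to $\mu\langle x,y\rangle$. Hence $\langle x,y\rangle=0$. The Riemann-Roch theorem gives $\dim R_\mu+\dim G_\mu=\deg(P-P^-)=\dim A_\mu$, which proves (1). Statement (2) follows by multiplying functions.

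For (3), extend a function $f$ with symbol $x\in R_\mu$ to nearby fibers. By (\ref{Action}), $Vf$ has order at least $-\mu-1$ and symbol $\mu x$. Thus $R_\mu\subset R_{\mu+1}$, and the other inclusion follows from (1).
\end{proof}

Fix a point $s\in\Delta$ and take all symbols on $X_s$. For an integer $n\geq1$, define subspaces of $A$ by
$$R(n)=\bigoplus_{n-1<\mu\leq n}R_\mu,\qquad G(n)=\bigoplus_{n-1<\mu\leq n}G_\mu.$$
They are $\sigma$-invariant. By Lemma \ref{SymbolLem},
\begin{equation}
\label{Periods}
G(n)=R(n)^\perp,\qquad R(n)\subset R(n+1),\qquad R(n)R(n')\subset R(n+n').
\end{equation}
Put $R'(n)=R(n)\cap A'$ and $G'(n)=G(n)\cap A'$. These spaces annihilate each other and have complementary dimensions in $A'$. Finally, let
$$\rho_n=\dim G'(n)-\dim\big(G'(n)\cap R'(n)\big).$$
This is the rank of $\langle\cdot,\cdot\rangle$ on $G'(n)$.

\subsection{A Lower Bound for the Rank}

\begin{proposition}
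\label{RankSum}
The rank of the family satisfies $r\geq\sum_{n\geq1}\rho_n$.
\end{proposition}

\begin{proof}
Since $k\geq1$, every class in $H$ is represented on $X_t$ by a differential with poles only at the $p_i$ and no residues. The representative is unique up to the differential of a function. Let $F^\mu_t\subset H$ consist of the classes of differentials of order at least $\mu$. This is a finite decreasing filtration with $F^0_t=E_t$. Every polar part without residues is realized by a differential. Therefore, for $\mu>0$ the graded pieces are
$$\gr^\mu=G_\mu,\qquad\gr^0=0,\qquad\gr^{-\mu}=A_{-\mu}/R_\mu.$$
By Lemma \ref{SymbolLem}, the $F^\mu$ are holomorphic subbundles of $H\times\Delta$. Their local sections are represented by holomorphic families of differentials of order at least $\mu$.

Let $\nabla$ denote differentiation with respect to $t$ in $H\times\Delta$. On a family of differentials it is given by the Lie derivative along $V$, as one sees by transporting a cycle that avoids the $p_i$ along the flow of $V$. The Lie derivative acts on local primitives by (\ref{Action}). Hence $\nabla F^\mu\subset F^{\mu-1}$. Let $N$ be the induced endomorphism of the graded space at $s$. For $\mu\notin\mathbb{Z}$, the map $N:\gr^\mu\to\gr^{\mu-1}$ is $-\mu$ times the map induced by the identity of $A_\mu=A_{\mu-1}$.

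We first compare the family with $\exp(-N)$. Choose a holomorphic frame $v_1,\ldots,v_{2g}$ near $s$ adapted to the filtration, and let $\mu_i$ be the weight of $v_i$. Write $\nabla v_i=\sum_j\Gamma_{ji}v_j$. Then $\Gamma_{ji}=0$ when $\mu_j<\mu_i-1$, and the entries of $\Gamma(s)$ with $\mu_j=\mu_i-1$ form the matrix $N$. Let $\Phi(t)$ be the matrix of parallel transport from $s$ to $t$, so that $\Phi'=-\Gamma\Phi$ and $\Phi(s)=I$. For any matrix, call the submatrix with columns of positive weight and rows of negative weight its \emph{corner}. The corner of $\Phi(t)$ represents the projection $E_s\to H/E_t$, so it has rank at most $r$.

For small $\varepsilon>0$, let $\Lambda_\varepsilon=\operatorname{diag}(\varepsilon^{\mu_i})$ and
$$\Phi_\varepsilon(\tau)=\Lambda_\varepsilon\Phi(s+\varepsilon\tau)\Lambda_\varepsilon^{-1}.$$
This matrix solves a linear differential equation whose coefficients are
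$$-\varepsilon^{1+\mu_j-\mu_i}\,\Gamma_{ji}(s+\varepsilon\tau).$$
As $\varepsilon\to0$ they converge to the entries of $-N$, uniformly for $0\leq\tau\leq1$. Thus $\Phi_\varepsilon(1)\to\exp(-N)$. Conjugation by a diagonal matrix preserves the rank of the corner, and rank cannot increase in a limit. Hence the corner of $\exp(-N)$ has rank at most $r$.

It remains to bound this rank from below. The graded space splits under $N$ according to the weight modulo one, and we discard the integer weights. For $0<\mu<1$, the corresponding summand is the chain
$$\cdots\to G_{\mu+1}\to G_\mu\to A_\mu/R_{1-\mu}\to A_\mu/R_{2-\mu}\to\cdots,$$
whose arrows are nonzero multiples of the natural maps. Any two flags in a vector space have a common adapted basis. Choose such a basis of $A_\mu$ for the flags $G(n)\cap A_\mu$ and $R(n)\cap A_\mu$. For a basis vector $x$, put
$$a(x)=\#\{n\mid x\in G(n)\},\qquad b(x)=\#\{n\mid x\notin R(n)\}.$$
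The chain is then a direct sum of Jordan blocks of $N$, one for each $x$. The block of $x$ has $a=a(x)$ vectors of positive weight followed by $b=b(x)$ vectors of negative weight.

Identify this block with the polynomials in a variable $y$ of degree less than $a+b$, so that $N=d/dy$. The part of positive weight consists of the multiples of $y^b$, and $\exp(-N)$ is the substitution $y\mapsto y-1$. The kernel of the corner therefore consists of the multiples of $y^b(y+1)^b$. It has dimension $\max(a-b,0)$, so the corner has rank $\min(a,b)$. Summing over all $\mu$ and $x$ gives
$$r\geq\sum_x\min(a(x),b(x))=\sum_{n\geq1}\#\{x\mid x\in G(n),\ x\notin R(n)\}=\sum_{n\geq1}\rho_n.\qedhere$$
\end{proof}

\section{Products of Polar Parts}

We now use the multiplication in (\ref{Periods}) to show that $G(5n)$ is small whenever $\rho_n$ is small. This is a statement about a finite set with a permutation. The point is that a subalgebra of $\C^\Omega$ is always nondegenerate for $\langle\cdot,\cdot\rangle$. So the subalgebras that obstruct growth in Kneser's theorem cannot account for a degenerate form.

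\begin{lemma}
\label{Products}
Let $\sigma$ be a permutation without fixed points of a set $\Omega$ with $m$ elements. Suppose it has $k$ cycles, and put $d=m-k$. Let $A'\subset\C^\Omega$ be the sum of the eigenspaces of $\sigma$ with eigenvalue different from one. For a $\sigma$-invariant subspace $R\subset A'$, put
$$\rho=d-\dim R-\dim(R\cap R^\perp).$$
Let $R^{[j]}$ be the span of the products of at least one and at most $j$ elements of $R$. Then
$$\dim R^{[2]}\geq d-\rho,\qquad\dim R^{[4]}\geq m-2\rho-1,\qquad\dim R^{[5]}\geq m-2\rho.$$
\end{lemma}

\begin{proof}
Put $Q=R\cap R^\perp$, $S_1=R+\C1$ and $S_2=Q+\C1$. For $j\in\{1,2\}$, let $T_j=(S_1S_2)^j$. Then $T_j\subset R^{[2j]}+\C1$.

Fix $j$ and let $B$ be the stabilizer of $T_j$. The space $T_j$ is the direct sum of its restrictions to the blocks of $B$. On each block, the stabilizer of $T_j$ consists of the constants, and so does the stabilizer of any partial product of its $2j$ factors. Apply Theorem \ref{Kneser} $2j-1$ times on each block and add the results. This gives
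\begin{equation}
\label{KneserSum}
\dim T_j\geq\dim B+j(\dim S_1B-\dim B)+j(\dim S_2B-\dim B).
\end{equation}

The algebra $B$ is $\sigma$-invariant. Write $B=B_0\oplus B'$, where $B_0$ is the space of $\sigma$-invariant elements and $B'=B\cap A'$. The form $\langle\cdot,\cdot\rangle$ is nondegenerate on $B$, since the indicator functions of the blocks are an orthogonal basis of non-isotropic vectors. As $B_0\perp B'$, it is also nondegenerate on $B'$. The subspaces $R\cap B$ and $Q\cap B$ of $B'$ are orthogonal, so
$$\dim(R\cap B)+\dim(Q\cap B)\leq\dim B'.$$
Moreover, $S_1B\supset R+B$ and $S_2B\supset Q+B$, and $\dim R+\dim Q=d-\rho$. Substituting into (\ref{KneserSum}) yields
\begin{equation}
\label{KneserSum2}
\dim T_j\geq\dim B_0+\dim B'+j(d-\rho-\dim B').
\end{equation}

For $j=1$ this gives $\dim T_1\geq1+d-\rho$, and the first inequality follows.

For $j=2$, consider the permutation that $\sigma$ induces on the blocks of $B$. The difference $\dim B'-\dim B_0$ is the sum of $l-2$ over its cycles, where $l$ is the length of the cycle. Likewise, $d-k$ is the sum of $e-2$ over the cycles of $\sigma$ on $\Omega$, and every term of this second sum is nonnegative. Each cycle of blocks is the image of a cycle of $\Omega$ that is at least as long, and distinct cycles of blocks come from distinct cycles of $\Omega$. Hence $\dim B'-\dim B_0\leq d-k$. Now (\ref{KneserSum2}) gives
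\begin{equation}
\label{FourFold}
\dim T_2\geq m-2\rho,
\end{equation}
and the second inequality follows.

For the third inequality, we may assume $R\neq0$, since otherwise $2\rho=2d\geq m$. Let $\Omega_1$ be the set of points where some element of $R$ is nonzero. It is a union of cycles. Let its complement have $m_2$ points and $k_2$ cycles, and put $d_2=m_2-k_2\geq m_2/2$. When $\Omega$ is replaced by $\Omega_1$, the number $\rho$ is replaced by $\rho-d_2$. By (\ref{FourFold}), the space $T_2$ formed on $\Omega_1$ has dimension at least
$$(m-m_2)-2(\rho-d_2)\geq m-2\rho.$$
A generic element of $R$ vanishes nowhere on $\Omega_1$. Multiplication by it embeds this space into $R^{[5]}$.
\end{proof}

\begin{proposition}
\label{GenusBound}
Consider a nonconstant family of genus $g\geq3$ and rank $r$, and let $d$ be the generic value of $d(\xi_t)$. Then
$$g\leq\frac{7d+29r}{2}+1.$$
\end{proposition}

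\begin{proof}
Apply Lemma \ref{Products} to $R=R'(n)$. The annihilator of $R$ in $A'$ is $G'(n)$, so $\rho=\rho_n$. By (\ref{Periods}), $R^{[j]}\subset R(jn)$. Passing to annihilators in $A$ gives
$$\dim G(2n)\leq k+\rho_n,\qquad\dim G(4n)\leq2\rho_n+1,\qquad\dim G(5n)\leq2\rho_n.$$
We also have $\rho_1\geq\dim G'(1)-\dim R'(1)=2\dim G'(1)-d$, and therefore
$$\dim G(1)\leq\frac{d+\rho_1}{2}+k.$$
The spaces $G(n)$ decrease with $n$. By (\ref{GenusSum}),
\begin{align*}
g&\leq\dim G(1)+2\dim G(2)+\dim G(4)+5\sum_{n\geq1}\dim G(5n)\\
&\leq\frac d2+3k+\frac92\rho_1+1+10\sum_{n\geq1}\rho_n.
\end{align*}
Since $k\leq d$, the claim follows from Proposition \ref{RankSum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We must show that $g\leq25r+8$. This is clear if $g\leq6r+6$. Otherwise, Proposition \ref{SmallSupport} gives $d\leq3r+2$. Then Proposition \ref{GenusBound} gives
$$g\leq\frac{7(3r+2)+29r}{2}+1=25r+8.\qedhere$$
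\end{proof}

\section{Applications}
\label{AppSect}

Each application comes from an upper bound on the rank of a family, which is then compared with Theorem \ref{Main}.

\subsection{Monodromy and Lyapunov Exponents}

\begin{proof}[Proof of Theorem \ref{Monodromy}]
Choose a disc in the base over which the family is nonconstant, and choose points $s,t$ in it where the rank $r$ is attained. Let $J_t$ be the complex structure on $H^1(X,\R)$ whose $\sqrt{-1}$-eigenspace is $E_t$, and put $h=J_s^{-1}J_t$. This symplectic operator expresses the Hodge inner product at $t$ in terms of the one at $s$. Hence it is diagonalizable with positive eigenvalues.

The fixed space of $h$ is $\{v\mid J_sv=J_tv\}$. It is invariant under $J_s$, and its complexification is the direct sum of $E_s\cap E_t$ and its conjugate. By (\ref{RankCodim}) it has dimension $2g-2r$. Thus exactly $r$ eigenvalues of $h$ are greater than one.

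It remains to see that $h\in G$. By the theorem of the fixed part, the monodromy invariants in each tensor power $H^{\otimes n}$ form a Hodge substructure that does not depend on the point of the base \cite[\S4.1]{Deligne}. So $J_s^{\otimes n}$ and $J_t^{\otimes n}$ agree on these invariants, and $h$ fixes them. The group $G$ is reductive \cite[\S4.2]{Deligne}. A reductive group is the full stabilizer of its invariant tensors \cite[Proposition 3.1]{DeligneHodge}, and the symplectic form identifies $H$ with its dual. Hence $h\in G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Spectrum}]
Pass to the orientating double covers if the differentials are not squares, and to square roots otherwise. Then $H^1(X,\R)$ becomes a flat summand of the Kontsevich-Zorich cocycle over a stratum of Abelian differentials. The measure is the affine measure of an affine invariant submanifold \cite{EM}, and this submanifold is a quasi-projective variety \cite{Filip1}. Let $G$ be the Zariski closure of the monodromy on $H^1(X,\R)$. By Filip's theorem \cite{Filip2}, the number of zero exponents equals the dimension of the space fixed by a maximal $\R$-split torus of $G$.

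After passing to a finite cover and normalizing, the surfaces $X$ form an algebraic family over a smooth base. This does not change the identity component of $G$. If the family is isotrivial, then $G$ is finite and every exponent is zero. Otherwise, let $h$ be the element given by Theorem \ref{Monodromy}. Its eigenvalues are positive, so it lies in a maximal $\R$-split torus. The fixed space of that torus has dimension at most $2g-2(g-8)/25$. The spectrum is symmetric, so at least $(g-8)/25$ exponents are positive.
\end{proof}

\subsection{Jacobians on Unitary Shimura Varieties}

\begin{proof}[Proof of Theorem \ref{Shimura}]
The preimage of $Z$ in the moduli space of curves is algebraic. If it is infinite, it contains a curve, and we obtain a nonconstant family over a disc whose Jacobians lie in $Z$. The preimage of $Z$ in Siegel space is a countable union of Hermitian symmetric subdomains, so the period matrices of the family all lie in one of them. Thus the CM field acts on $H$ and preserves every $E_t$.

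For the $i$-th pair of conjugate embeddings, one of the two eigenspaces has dimension $p_i+q_i$ and meets every $E_t$ in dimension $p_i$. It therefore meets $E_s\cap E_t$ in dimension at least $p_i-q_i$. Since $g=\sum_i(p_i+q_i)$, equation (\ref{RankCodim}) gives $r\leq2\sum_iq_i$. Theorem \ref{Main} then gives $g\leq50\sum_iq_i+8$, a contradiction.
\end{proof}

\section{Families of Small Rank}
\label{ExampleSect}

We finish by checking that the order of growth in Theorem \ref{Main} is correct. The examples are classical cyclic covers.

\begin{proposition}
\label{Example}
For $n\geq2$, the family $y^{3n}=x(x-1)(x-t)$ has genus $g=3n-2$ and rank at most $(g-1)/3$.
\end{proposition}

\begin{proof}
The genus follows from the Riemann-Hurwitz formula. A basis of $E_t$ is given by the differentials $x^a\,dx/y^j$ with $a\geq0$ and $n(a+1)<j<3n$. Decompose $H$ into eigenspaces of the deck group. The eigenspace with index $j$ is spanned by the basis elements with index $j$ and the conjugates of those with index $3n-j$. For $j\geq2n$ there are none of the second kind, so the whole eigenspace lies in every $E_t$. The remaining basis elements are the $n-1$ differentials $dx/y^j$ with $n<j<2n$. Hence the rank is at most $n-1=(g-1)/3$.
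\end{proof}

\begin{remark}
For even $n$ this family is the Teichm\"uller curve generated by $dx/y^{3n/2}$, one of the square-tiled cyclic covers of \cite{FMZ}. For $n=2$ it is the genus four example of \cite{FM}.
\end{remark}

We know no family of smaller rank, and we propose the following sharp form of Theorem \ref{Main}.

\begin{conjecture}
Every nonconstant family of Riemann surfaces of genus $g\geq2$ has rank at least $(g-1)/3$.
\end{conjecture}

\end{document}
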